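\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\Q{\mathbf{Q}}
\newcommand\T{\mathcal{T}}
\newcommand\Tbar{\overline{\mathcal{T}}}
\newcommand\Hm{\mathcal{H}^m}
\newcommand\step[2]{\medskip\noindent{\bf Step #1 (#2): }}
\newcommand\done{\hfill$\diamond$\bigskip}

\DeclareMathOperator\Mod{Mod}
\DeclareMathOperator\Isom{Isom}
\DeclareMathOperator\Fix{Fix}
\DeclareMathOperator\Conf{Conf}
\DeclareMathOperator\rank{rank}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\Int{int}

\title{Royden's theorem for arbitrary invariant metrics\\ on Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Fix an orientable surface $S=S_{g,n}$ of genus $g$ with $n$ punctures, and assume that $\xi=3g-3+n\geq 2$. Its Teichm\"uller space $\T$ is diffeomorphic to $\R^m$, where $m=2\xi$. We write $\Mod(S)$ and $\Mod^\pm(S)$ for the mapping class group and the extended mapping class group. The surfaces $S_{1,2}$ and $S_{2,0}$ have the same Teichm\"uller spaces as $S_{0,5}$ and $S_{0,6}$, and their mapping class groups act through finite index subgroups of those of the spheres. So nothing is lost by excluding $S_{1,2}$ and $S_{2,0}$, and then $\Mod^\pm(S)$ acts faithfully on $\T$.

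Royden \cite{Ro} and Earle--Kra \cite{EK} showed that every isometry of the Teichm\"uller metric $d_\T$ comes from $\Mod^\pm(S)$. Farb and Weinberger discovered that this has little to do with the particular metric, and Avramidi made their result exact.

\begin{theorem}[Farb--Weinberger \cite{FW}, Avramidi \cite{Av1,Av2}]
\label{theorem:old}
Let $\Gamma<\Mod(S)$ have finite index, and let $d$ be a complete, $\Gamma$-invariant Finsler metric on $\T$ of finite covolume.
\begin{enumerate}
\item[a.] $\Gamma$ has finite index in $\Isom(\T,d)$. If $d$ is $\Mod^\pm(S)$-invariant then $\Isom(\T,d)=\Mod^\pm(S)$.
\item[b.] If $g\geq 3$ then $(\T,d)$ has no point of symmetry.
\end{enumerate}
\end{theorem}

Finite volume is needed there even to see that the isometry group is discrete: the argument of \cite{FW} starts by showing that $\Gamma$ meets the identity component in a lattice. The other two hypotheses exclude familiar examples, such as the Weil--Petersson metric and the length spectrum metric.

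Here we prove discreteness with no assumption on volume, and we remove the completeness, Finsler and genus hypotheses altogether. By a {\em metric} on $\T$ we mean any distance function that induces the usual topology. A $\Gamma$-invariant metric has {\em finite covolume} if $\T$ is covered by the $\Gamma$-translates of a Borel set whose $m$-dimensional Hausdorff measure $\Hm$ is finite. Finite covolume metrics have Hausdorff dimension $m$, and so do all Riemannian and Finsler metrics.

\begin{theorem}
\label{theorem:main}
Let $\Gamma<\Mod(S)$ have finite index, and let $d$ be any $\Gamma$-invariant metric on $\T$ of Hausdorff dimension less than $m+2$.
\begin{enumerate}
\item[a.] $\Isom(\T,d)$ is discrete and acts properly discontinuously.
\item[b.] If $d$ has finite covolume, then the inclusion of $\Gamma$ extends to an injective homomorphism $\Isom(\T,d)\to\Mod^\pm(S)$. In particular, if $d$ is also $\Mod^\pm(S)$-invariant then $\Isom(\T,d)=\Mod^\pm(S)$.
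\item[c.] If $d$ has finite covolume, then no isometric involution has an isolated fixed point. Thus $(\T,d)$ has no point of symmetry.
\end{enumerate}
\end{theorem}

Since $d_\T$ has finite covolume \cite{Mc}, we obtain the following.

\begin{corollary}
\label{corollary:dominated}
If $d$ is a $\Mod^\pm(S)$-invariant metric on $\T$ with $d\leq c\,d_\T$ for some constant $c$, then $\Isom(\T,d)=\Mod^\pm(S)$.
\end{corollary}

\noindent
{\bf Remarks. }
\begin{enumerate}
\item By Wolpert's inequality, Corollary \ref{corollary:dominated} applies to the length spectrum metric $\sup_\alpha|\log \ell_x(\alpha)-\log\ell_y(\alpha)|$. Finding its isometry group is recorded as an open problem in \cite{Pap}, after Problem 4.8. An isometry of Thurston's asymmetric metric preserves the length spectrum metric, so we recover Walsh's theorem \cite{Wa}. The corollary also applies to the Carath\'eodory distance and, by \cite{Li}, to the Weil--Petersson metric, where it recovers the theorem of Masur--Wolf \cite{MW}.

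\item The bound on Hausdorff dimension is used only to show that $\Isom(\T,d)$ is a Lie group. A proof of the Hilbert--Smith conjecture has been announced in the preprint \cite{OAI}. Granting it, part (a) holds for every $\Gamma$-invariant metric. None of the results stated here depends on that preprint.

\item The proofs of (b) and (c) apply to any properly discontinuous group that contains $\Gamma$ and preserves a Borel measure of finite $\Gamma$-covolume which is positive on open sets. They therefore cover nonreversible Finsler metrics too, after applying (a) to the symmetrized distance.
\end{enumerate}

The main new ingredient is a sphere in the thick part of $\T$ whose antipodal points are far apart but cannot be unlinked. For a space $X$, let $\Conf(X)$ be the complement of the diagonal in $X\times X$, so that $\Conf(\T)\simeq S^{m-1}$. Call two points {\em $C$-close} if some $\Gamma$-translate of the set $C$ contains both.

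\begin{theorem}
\label{theorem:sphere}
Let $\Gamma<\Mod(S)$ be torsion-free of finite index. There is a compact set $D\subset\T$ with the following property. For each compact $C\subset\T$ there is a continuous map $\phi:S^{m-1}\to\Gamma D$ such that $\phi(q)$ and $\phi(-q)$ are never equal or $C$-close, and such that
$$\Phi:S^{m-1}\to\Conf(\T),\qquad \Phi(q)=(\phi(q),\phi(-q))$$
is a homotopy equivalence.
\end{theorem}

Obstructing group actions by configurations of distant points is an idea of Bestvina--Kapovich--Kleiner \cite{BKK}. Despotovic \cite{De} applied it to $\Mod(S)$, and that result is an input to \cite{FW}. Those obstructions are defined mod $2$. Ours has degree $\pm1$, so it works at every prime, and it applies to fixed sets that are not manifolds. A different dimension count for pairs of multicurves, in the spirit of the one that begins our proof, appears in \cite{Av2}.

Our last theorem shows that neither finite index nor, in (b) and (c), finite covolume can be dropped.

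\begin{theorem}
\label{theorem:sharp}
\begin{enumerate}
\item[a.] Let $S$ be closed of genus $g\geq3$, with Torelli group $\mathcal I_g$. Then Torelli space $\T/\mathcal I_g$ is diffeomorphic to $W\times\R^3$ for some manifold $W$. Moreover $\T$ has a complete, $\mathcal I_g$-invariant Riemannian metric of finite $\mathcal I_g$-covolume whose isometry group contains ${\rm O}(3)$.
\item[b.] For every $S$ there is a complete, $\Mod^\pm(S)$-invariant Riemannian metric on $\T$ which has a point of symmetry, and whose isometry group contains $\Mod^\pm(S)*\Z/2\Z$.
\end{enumerate}
\end{theorem}

Farb \cite{Fa}, after his Conjecture 4.1, raised the hope that discreteness might persist for $\mathcal I_g$-invariant metrics. Part (a) shows that it does not. Part (b) is a variant of an example of Avramidi \cite{Av1}, who produced isometry groups containing $\Gamma*\Z$.

\section{Proof of Theorem \ref{theorem:sphere}}
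\label{section:sphere}

For $x\in\T$ let $\Sigma_x\cong S^{m-1}$ be the sphere of unit area holomorphic quadratic differentials on $x$. For $q\in\Sigma_x$ let $V(q)$ be the measured lamination corresponding to the vertical foliation, so that $V(-q)$ corresponds to the horizontal one. The map $V$ is continuous, and every nonzero measured lamination $\lambda$ satisfies
\begin{equation}
\label{eq:fill}
i(\lambda,V(q))+i(\lambda,V(-q))>0
\end{equation}
(see \cite{GM}). We will take a large Teichm\"uller sphere about a generic point and push it into the thick part.

\step{1}{A generic basepoint}
We claim that $x$ can be chosen so that, for every $q\in\Sigma_x$, at least one of $V(q)$ and $V(-q)$ is not a weighted multicurve.

Suppose both are weighted multicurves. Then the flat surface is a union of at most $\xi$ vertical cylinders, and also of at most $\xi$ horizontal cylinders. The leaves through the zeros and punctures cut it into rectangles whose side lengths are the widths of these cylinders. Up to isotopy there are countably many such patterns of rectangles on $S$. For a fixed pattern, the point of $\T$ depends only on the widths, up to a common scale factor. It is therefore given by a map from an open simplex of dimension at most $2\xi-1$. Stretching each rectangle affinely shows that this map is locally Lipschitz for $d_\T$. As $2\xi-1<m$, its image has measure zero. This proves the claim, and we fix such an $x$.

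\step{2}{Intersections of pants decompositions}
Let $q_j\to q$ in $\Sigma_x$, and let $P_j$ and $P_j'$ be pants decompositions with
$$i(P_j,V(q_j))\to0\qquad\text{and}\qquad i(P'_j,V(-q_j))\to0.$$
We claim that $i(P_j,P_j')$ is unbounded.

Realize everything geodesically in one hyperbolic metric. After passing to a subsequence, $P_j$ and $P'_j$ converge in the Hausdorff topology to compact geodesic laminations $L$ and $L'$. No leaf of $L$ crosses $V(q)$ transversely, since otherwise $P_j$ would contain arcs with $V(q_j)$-measure bounded below. Likewise no leaf of $L'$ crosses $V(-q)$.

By Step 1 and symmetry, we may assume that $V(q)$ has a minimal component $\lambda$ that is not a closed curve. Such a lamination does not fit inside a pair of pants, so it meets every pants decomposition. Hence it meets both $L$ and $L'$. As $L$ does not cross $\lambda$, it contains a leaf of $\lambda$, and so $L\supset\lambda$ by minimality. By (\ref{eq:fill}), $\lambda$ crosses $V(-q)$. Thus $L'$ does not contain $\lambda$, and so it contains no leaf of $\lambda$. It follows that some leaf of $L'$ crosses $\lambda$.

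Since $\lambda$ has no isolated leaves, $L$ and $L'$ have infinitely many transverse intersection points. Any finite number of these persist as crossings of the geodesics $P_j$ and $P_j'$ for large $j$. This proves the claim.

\step{3}{Antipodal points move apart}
Let $e(t,q)$ be the point at time $t\geq0$ on the Teichm\"uller ray from $x$ determined by $q$. By Teichm\"uller's theorem, $tq\mapsto e(t,q)$ is a homeomorphism $\R^m\to\T$. So for each $t>0$ the map
\begin{equation}
\label{eq:round}
\Sigma_x\to\Conf(\T),\qquad q\mapsto(e(t,q),e(t,-q))
\end{equation}
is a homotopy equivalence.

At $e(t,q)$ the lamination $V(q)$ has extremal length $\exp(-2t)$. Recall the inequalities $i(\alpha,\lambda)^2\leq\Ext(\alpha)\Ext(\lambda)$ of Minsky \cite{Mi} and $\Ext(\alpha)\leq\frac12\ell(\alpha)\exp(\ell(\alpha)/2)$ of Maskit \cite{Ma}. They show that a curve $\alpha$ of hyperbolic length at most $b$ at $e(t,q)$ satisfies
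\begin{equation}
\label{eq:short}
i(\alpha,V(q))\leq c(b)\exp(-t).
\end{equation}

Let $\Tbar$ be Harvey's bordification (\cite{Hv}; see also \cite{I3}). It is obtained by letting the length coordinates take the value $0$ in every Fenchel--Nielsen chart, with twists measured as angles. It is a manifold with corners with interior $\T$, and $\Gamma$ acts on it freely, properly and cocompactly.

Let $C_2\subset\Tbar$ be compact. We claim that, for all large $t$, the points $e(t,q)$ and $e(t,-q)$ are not $C_2$-close for any $q$. By compactness there are a number $b$ and a finite set $\mathcal P$ of pants decompositions such that, at each point of $C_2$, some member of $\mathcal P$ has all lengths at most $b$. Suppose that $\gamma_jC_2$ contains both points $e(t_j,\pm q_j)$, where $t_j\to\infty$ and $q_j\to q$. By (\ref{eq:short}) we can choose $P_j,P'_j\in\gamma_j\mathcal P$ satisfying the hypotheses of Step 2. But $i(P_j,P_j')$ is bounded because $\mathcal P$ is finite. This contradiction proves the claim.

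\step{4}{Pushing into the thick part}
Push $\Tbar/\Gamma$ into its interior along a collar, and lift. This gives an equivariant homotopy $r_s:\Tbar\to\Tbar$, $0\leq s\leq1$, with $r_0={\rm Id}$, $r_s(\T)\subset\T$, and $r_1(\Tbar)\subset\Gamma D$ for a compact set $D\subset\T$.

Given $C$, choose a compact set $C_1\supset C$ with $\Gamma C_1=\Tbar$. Only finitely many translates of $\bigcup_sr_s(C_1)$ meet $C_1$. Hence there is a compact set $C_2$ containing $r_s^{-1}(C_1)$ for all $s$. Take $t$ as in Step 3. For every $s$ and $q$, the points $r_se(t,q)$ and $r_se(t,-q)$ are not $C_1$-close, and in particular they are distinct. So for $\phi(q)=r_1e(t,q)$, the map $\Phi$ is homotopic in $\Conf(\T)$ to (\ref{eq:round}).
\done

\section{Proof of Theorem \ref{theorem:main}(a)}
\label{section:discrete}

We may assume that $\Gamma$ is torsion-free. Let $G=\Isom(\T,d)$, with the compact-open topology, and let $G_0$ be its identity component. We will use the following standard consequence of the classification of subgroups in \cite{I1}. It holds on every surface with $\xi\geq1$.

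\begin{quote}
(N) A nontrivial normal subgroup of a torsion-free finite index subgroup $\Gamma<\Mod(S)$ contains two independent pseudo-Anosov elements. Powers of these generate a free group of rank $2$, and only the identity of $\Gamma$ commutes with both of them.
\end{quote}

In particular, two nontrivial normal subgroups of $\Gamma$ have nontrivial intersection, since otherwise they would commute.

\step{1}{$G$ is a Lie group acting properly}
The isometry group of a connected, locally compact metric space is locally compact and acts properly. This is the theorem of van Dantzig and van der Waerden (see \cite{MS}). If $G$ is not a Lie group then, as it acts faithfully on a connected manifold, it contains the $p$-adic integers $\Z_p$ for some $p$ (see the introduction of \cite{Par}).

We now follow Repov\v s--\v S\v cepin \cite{RS}. Yang \cite{Ya} proved that the quotient of a connected $m$-manifold by a faithful $\Z_p$-action has dimension at least $m+2$. On the other hand, the projection $\T\to\T/\Z_p$ is $1$-Lipschitz for the quotient metric, so $\T/\Z_p$ has Hausdorff dimension less than $m+2$. This is impossible, since topological dimension is at most Hausdorff dimension (\cite{HW}, Chapter VII).

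\step{2}{$\Gamma$ normalizes no nontrivial compact subgroup of $G$}
For smooth actions this is due to Avramidi \cite{Av1}, by a different argument.

Suppose that $K\neq1$ is such a subgroup, and pick $f\in K$ of prime order $p$. Let $Z$ be the centralizer of $f$ in the closed subgroup $K\Gamma$. A compact Lie group has finitely many conjugacy classes of elements of order $p$. So a finite index subgroup of $\Gamma$ preserves the $K$-conjugacy class of $f$, and this subgroup lies in $KZ=ZK$. Thus, with $D$ as in Theorem \ref{theorem:sphere}, we have $\Gamma D\subset ZD_0$ for some compact $D_0\subset\T$.

The group $Z$ preserves $F=\Fix(f)$. The plan is to use this to move $\Phi$ homologically into a small neighborhood of $\Conf(F)$, which is too small to carry it. In this step all coefficients are $\Z/p\Z$, and cohomology is \v Cech cohomology.

By Smith theory (\cite{Bo}, Chapters III and V), $F$ is a nonempty, acyclic, orientable cohomology manifold. Its dimension $r$ is less than $m$, since it is a proper closed subset of $\R^m$. We need two consequences.

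First, Poincar\'e duality gives $H^k(F\times F,\Conf(F))\cong H^{k-r}(F)$. Hence $H^{m-1}(\Conf(F))=0$. By continuity of \v Cech cohomology, the generator $u$ of $H^{m-1}(\Conf(\T))$ vanishes on some open neighborhood $O$ of $\Conf(F)$ in $\Conf(\T)$.

Second, every compact $Y\subset F$ lies in a compact $Y'\subset F$ such that restriction from $Y'$ to $Y$ is zero on reduced cohomology. Indeed, $F$ is cohomologically locally connected, so this restriction has finite rank whenever $Y'$ is a neighborhood of $Y$ in $F$ (\cite{Br}, II.17). The cohomology groups of a compact exhaustion of $F$ therefore satisfy the Mittag-Leffler condition. So the images in $H^*(Y)$ stabilize to the image of $H^*(F)$, and $F$ is acyclic.

For a compact set $B\subset\T$, let $B^+$ be the union of the $Z$-translates of $B$ that meet $B$. It is compact by properness. We can now choose closed balls $B_0\subset\dots\subset B_m$ in $\T\cong\R^m$ such that:
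\begin{enumerate}
\item[(i)] $B_0$ meets $F$, $D_0\subset\Int B_0$, and $B_{k-1}^+\subset\Int B_k$;
\item[(ii)] restriction from $F\cap B_k$ to $F\cap B_{k-1}^+$ is zero on reduced cohomology.
\end{enumerate}
Apply Theorem \ref{theorem:sphere} with $C=KB_m$. Then no $Z$-translate of $B_m$ contains both $\phi(q)$ and $\phi(-q)$. Triangulate $S^{m-1}$ so finely that for each simplex $\sigma$ there are $z_\sigma,z'_\sigma\in Z$ with $\Phi(\sigma)\subset z_\sigma B_0\times z'_\sigma B_0$. For $\sigma$ of dimension $k$ put
$$Q_\sigma=z_\sigma B_k\times z'_\sigma B_k,\qquad\text{and, if $k\geq1$,}\qquad Q^-_\sigma=z_\sigma B^+_{k-1}\times z'_\sigma B^+_{k-1}.$$
If $\tau$ is a proper face of $\sigma$ then $z_\tau B_0$ meets $z_\sigma B_0$ and $z'_\tau B_0$ meets $z'_\sigma B_0$. Hence $Q_\tau\subset Q_\sigma^-\subset\Int Q_\sigma$. Also $Q_\sigma$ misses the diagonal, since otherwise both of its factors would lie in $z_\sigma B_m$. Thus $\sigma\mapsto Q_\sigma$ is an acyclic carrier for $\Phi$ in $\Conf(\T)$.

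Put $A=F\times F$. By (ii) and the K\"unneth formula, restriction from $A\cap Q_\sigma$ to $A\cap Q^-_\sigma$ is zero on reduced cohomology. We choose sets $U_\sigma\supset U_\sigma^-$ by downward induction on $\dim\sigma$, as follows. Let $U_\sigma$ be a compact polyhedral neighborhood of $A\cap Q_\sigma$ in the ball $Q_\sigma$. Take it small enough to lie in $O$, and in $U_\rho^-$ for every simplex $\rho$ having $\sigma$ as a proper face. If $\dim\sigma\geq1$, the reduced cohomology of $U_\sigma$ is finite-dimensional and dies on $A\cap Q_\sigma^-$. So it dies on some open neighborhood $U^-_\sigma\subset U_\sigma$ of $A\cap Q_\sigma^-$ in $\T\times\T$. Dually, $U_\sigma^-\to U_\sigma$ is zero on reduced singular homology.

Now define a chain map $c$ from the simplicial chains of $S^{m-1}$ to the singular chains of $O$, with $c(\sigma)$ supported in $U_\sigma$. Send each vertex $v$ to a point of $U_v$. For a higher simplex, $c(\partial\sigma)$ is a reduced cycle in $U^-_\sigma$, and we let $c(\sigma)$ be a chain in $U_\sigma$ bounded by it. Since $c$ and $\Phi$ have a common acyclic carrier, they are chain homotopic in $\Conf(\T)$. Therefore $u$ vanishes on $\Phi_*[S^{m-1}]$. This contradicts the fact that $\Phi$ is a homotopy equivalence.

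\step{3}{A lower bound for real rank}
This step replaces the use of lattices. For a connected Lie group $L$, form $\widehat L$ by dividing first by the solvable radical, then by the center, and then by the compact simple factors. We begin with the following claim.

\begin{quote}
(P) If $\Lambda<L$ is discrete and has no nontrivial amenable normal subgroup, then $\Lambda\to\widehat L$ is injective with discrete image.
\end{quote}

Consider the three projections in turn. The kernel of each meets the discrete group $\Lambda$ in a solvable or finite normal subgroup, so each is injective on $\Lambda$. The third projection is proper, so it preserves discreteness. For the first two, let $J$ be the identity component of the closure of the image. Then $J$ is solvable. For the first projection this is Auslander's theorem (\cite{Ra}, Theorem 8.24). For the second, all commutators in the closure of $\Lambda\cdot(\text{center})$ lie in the discrete group $\Lambda$, so $J$ is abelian. In both cases $\Lambda\cap J$ is a solvable normal subgroup of $\Lambda$ that is dense in $J$. Thus $J=1$, proving (P).

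Next we prove the following, for every surface with $\xi\geq1$.

\begin{quote}
(R) Let $H$ be connected and semisimple, with trivial center and no compact factors. If a torsion-free finite index subgroup $\Gamma<\Mod(S)$ embeds discretely in $H$, then $\rank_\R H\geq\xi$.
\end{quote}

This is clear for $\xi=1$. For $\xi\geq2$ choose a curve $\alpha$ that is nonseparating if $g>0$, and that surrounds two punctures if $g=0$. Just one component $S'$ of $S-\alpha$ is not a pair of pants, and $\xi(S')=\xi-1$. Let $t_0\in\Gamma$ be a nontrivial power of the Dehn twist $T_\alpha$, and let $L$ be the identity component of the centralizer of $t_0$ in $H$. This centralizer has finitely many components, as $H$ is the identity component of a real algebraic group. So some finite index subgroup $\Delta$ of the stabilizer of $\alpha$ in $\Gamma$ lies in $L$ and fits into an exact sequence
$$1\to\langle t\rangle\to\Delta\to\Gamma'\to1,$$
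where $t$ is a nontrivial power of $t_0$ and $\Gamma'<\Mod(S')$ is torsion-free of finite index.

The element $t$ is central in $L$, and $\Gamma'$ is discrete in $L/\langle t\rangle$. By (N), (P) and induction, a Levi subalgebra $\mathfrak l$ of the Lie algebra of $L$ has real rank at least $\xi-1$. It remains to show that $\rank_\R\mathfrak l<\rank_\R H$.

If not, a maximal $\R$-split abelian subalgebra $\mathfrak a$ of $\mathfrak l$ is also one for $H$. Its centralizer in $H$ is then $K_0\times\exp\mathfrak a$ with $K_0$ compact. Write $t=k\exp X$ accordingly. On the root space of a root $\beta$, the eigenvalues of $\Ad(t)$ have modulus $\exp\beta(X)$. But $\Ad(t)$ is trivial on $\mathfrak l$, and the roots of $\mathfrak l$ span $\mathfrak a^*$. So $X=0$ and $t\in K_0$. This is impossible because $\langle t\rangle$ is infinite and discrete, and (R) follows.

\step{4}{$\Gamma\cap G_0$ is trivial}
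Suppose that the normal subgroup $\Gamma_0=\Gamma\cap G_0$ of $\Gamma$ is nontrivial. It is discrete in $G_0$. Its largest amenable normal subgroup is normal in $\Gamma$, and hence is trivial by (N). By (P), $\Gamma_0$ embeds discretely in $H=\widehat{G_0}$.

Conjugation gives an action of $\Gamma$ on $H$, and ${\rm Out}(H)$ is finite. After replacing $\Gamma$ by a finite index subgroup containing $\Gamma_0$, we get a homomorphism $\psi:\Gamma\to{\rm Inn}(H)=H$ extending the embedding of $\Gamma_0$. Its kernel meets $\Gamma_0$ trivially, so $\psi$ is injective by (N).

The image of $\psi$ is also discrete. To see this, take independent pseudo-Anosov elements $a,b\in\Gamma_0$, and suppose that $\psi(\gamma_j)\to1$. The commutators $[\gamma_j,a]$ and $[\gamma_j,b]$ lie in $\Gamma_0$ and their images tend to $1$. They are thus eventually trivial, and then $\gamma_j=1$ by (N).

By (R), the real rank $r$ of $H$ is at least $\xi$. Since $G_0$ acts on $\T$ with compact stabilizers, a $G_0$-orbit fibers over the symmetric space $X_H$ of $H$. Therefore
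$$2\xi=m\geq\dim X_H=r+\sum_{\beta>0}m_\beta\geq 2r\geq2\xi,$$
where $m_\beta$ is the multiplicity of the restricted root $\beta$. Equality holds throughout, so every positive root is simple and has multiplicity one. That is, $H={\rm PSL}_2(\R)^\xi$. The kernels of the projections of $\Gamma$ to the factors have trivial intersection, so by (N) one projection is injective. But nontrivial elements of ${\rm PSL}_2(\R)$ have abelian centralizers, while the centralizer in $\Gamma$ of the twist $t$ of Step 3 is nonabelian. This is a contradiction.

\step{5}{$G_0$ is trivial}
By Step 2 it is enough to show that $G_0$ is compact. Suppose that it is not.

The compact set $\{h\in G:hD\cap D\neq\emptyset\}$ meets finitely many cosets of $G_0$. By Step 4, the set $E$ of elements of $\Gamma$ lying in these cosets is finite. If a point of $\gamma D$ and a point of $\gamma'D$ lie in one $G_0$-orbit, then $\gamma^{-1}\gamma'\in E$, so the two points are $ED$-close. Apply Theorem \ref{theorem:sphere} with $C=ED$. Then $\phi(q)$ and $\phi(-q)$ always lie in different $G_0$-orbits.

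Let $B$ be a closed ball containing the image of $\phi$. As $G_0$ is noncompact and acts properly, there is a path $h_s$ in $G_0$ with $h_0=1$ and $h_1B\cap B=\emptyset$. The maps
$$q\mapsto(\phi(q),h_s\phi(-q))$$
form a homotopy in $\Conf(\T)$ from $\Phi$ to a map into the contractible set $B\times h_1B\subset\Conf(\T)$. This contradicts Theorem \ref{theorem:sphere}.
\done

\section{Proof of Theorem \ref{theorem:main}(b)}

By part (a), $G=\Isom(\T,d)$ acts properly discontinuously. Let $\Omega$ be a Borel set of finite measure with $\Gamma\Omega=\T$, and let $B$ be a nonempty, relatively compact open set. Then $\Hm(B)>0$ because $B$ has topological dimension $m$ (\cite{HW}, Chapter VII). There is a number $N$ such that each point lies in $hB$ for at most $N$ elements $h\in G$. If the $h_i$ represent the cosets in $\Gamma\backslash G$, then
$$N\,\Hm(\Omega)\geq\sum_{h\in G}\Hm(hB\cap\Omega)=\sum_i\sum_{\gamma\in\Gamma}\Hm(h_iB\cap\gamma^{-1}\Omega)\geq[G:\Gamma]\,\Hm(B).$$
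So $[G:\Gamma]<\infty$, and some finite index subgroup $\Gamma_1<\Gamma$ is normal in $G$.

We finish in the manner of \cite{FW,Av1}. By Ivanov \cite{I2} and Korkmaz \cite{Ko}, every automorphism of $\Gamma_1$ is conjugation by a unique element of $\Mod^\pm(S)$. (Here we use that $S\neq S_{1,2},S_{2,0}$.) The conjugation action of $G$ on $\Gamma_1$ thus defines a homomorphism
$$\iota:G\to\Mod^\pm(S)$$
which is the identity on $G\cap\Mod^\pm(S)$. Its kernel meets $\Gamma$ trivially, so it is a finite normal subgroup of $G$. It is trivial by Step 2 of \S\ref{section:discrete}. If $G\supset\Mod^\pm(S)$, then injectivity of $\iota$ forces $G=\Mod^\pm(S)$.
\done

\section{Proof of Theorem \ref{theorem:main}(c)}

Suppose that $\tau\in G$ is an involution with an isolated fixed point. We start as in \cite{FW}. Smith theory says that $\Fix(\tau)$ is connected, so it is one point. The centralizer of $\tau$ fixes this point and is therefore finite. By part (b), the involution $\sigma=\iota(\tau)$ has finite centralizer in $\Gamma$, and hence in $\Mod(S)$. In low genus this does happen, so a further argument is needed.

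\step{1}{Two invariant pants decompositions}
Realize $\sigma$ as an isometric involution of a hyperbolic metric on $S$. Suppose that it preserves orientation. The quotient is not a sphere with three distinguished points, since $S$ is not a sphere with at most four punctures. So the quotient contains an essential curve. The multitwist about its preimage commutes with $\sigma$, a contradiction.

Thus $\sigma$ reverses orientation, and $\sigma T_\alpha\sigma^{-1}=T_{\sigma\alpha}^{-1}$. If $\alpha$ and $\sigma\alpha$ were disjoint and not isotopic, then $T_\alpha T_{\sigma\alpha}^{-1}$ would be an infinite order element commuting with $\sigma$. So $\sigma$ preserves each component of any invariant multicurve.

Let $P$ be a maximal invariant geodesic multicurve. We claim that it is a pants decomposition. If a component $Y$ of $S-P$ is not a pair of pants, then $\sigma Y=Y$ by the previous paragraph. In each of the following cases we find an invariant essential curve in $Y$, contradicting maximality. If $\sigma$ fixes a closed geodesic in $Y$ pointwise, take that geodesic. If $Y/\sigma$ is nonorientable, take the preimage of a one-sided curve; it is essential because $\sigma$ exchanges its two sides. Otherwise $Y$ is the double of an orientable surface along boundary lines. This surface is neither an ideal triangle nor a once-punctured monogon, since those double to pairs of pants. It therefore contains a simple arc cutting off neither a disk nor a spike, and we take the double of this arc.

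For $\alpha\in P$, the curves in the component of $S-(P-\alpha)$ containing $\alpha$ are parametrized by $\Q\cup\{\infty\}$, with $\alpha=\infty$. Since $\sigma$ reverses orientation, it acts on them by $s\mapsto k-s$ for some integer $k$. It fixes the curve $k/2$, which crosses $\alpha$. Replace $\alpha$ by this curve, and do the same in turn for each of the original curves of $P$. The result is a pants decomposition $P'$ by invariant curves that has no curve in common with $P$.

\step{2}{The twist flats link}
Let $A,A'\cong\Z^\xi$ be the intersections of $\Gamma$ with the twist groups of $P$ and $P'$. Then $A\cap A'=1$. Since $\iota$ is injective, conjugation by $\tau$ inverts every element of $A$ and of $A'$.

The group $A\rtimes\langle\tau\rangle$ acts on $E=A\otimes\R$, with $\tau$ acting as $-1$. In the cubulation with vertex set $\frac12A$, the vertices have stabilizers of order $2$ and the other cells are permuted freely. Every involution of $\T$ has a fixed point by Smith theory, and $\T$ is contractible. So there is an equivariant map $e_0:E\to\T$. Define $e_0':E'\to\T$ in the same way.

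The set of points of $\T$ where all curves of $P$ have length $\epsilon$ is contractible and $A$-invariant. Hence there is an $A$-equivariant homotopy $e_s$ from $e_0$ to a map $e_1$ into this set. Define $e'_s$ similarly. For small $\epsilon$, the collar lemma shows that $e_1$ and $e_1'$ have disjoint images.

The actions on $E$ and $E'$ are cocompact, $\Gamma$ acts properly on $\T$, and $(a,a')\mapsto a^{-1}a'$ is injective. It follows that the set of $(v,v')$ with $e_s(v)=e'_s(v')$ for some $s$ is bounded. So on a large sphere about $0$ in $E\times E'\cong\R^m$, the maps $e_s\times e'_s$ form a homotopy in $\Conf(\T)$. At $s=1$ the map extends over the ball, so it is null-homotopic. At $s=0$ it takes the antipodal map to the diagonal action of $\tau$. A null-homotopy and its image under $\tau$ then combine to give an equivariant map $S^m\to\Conf(\T)$.

But $\tau$ has only one fixed point, so it acts freely on the manifold $\Conf(\T)\simeq S^{m-1}$. Let $w$ be the mod $2$ class of this double cover. By the Gysin sequence, multiplication by $w$ is injective in degrees at least $m$, so $w^m=0$ by finite-dimensionality. However, our equivariant map pulls $w^m$ back to the nonzero class in $H^m(\R P^m;\Z/2\Z)$. This is a contradiction.
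\done

\section{Proof of Theorem \ref{theorem:sharp}(a)}

Let $M=\T/\mathcal I_g$ and $k=3g-5$, so that $k\geq4$ and $m=2k+4$. Bestvina--Bux--Margalit \cite{BBM} proved that $\mathcal I_g$ has cohomological dimension $k$. By the Eilenberg--Ganea theorem, $M$ is homotopy equivalent to a countable $k$-dimensional complex $K$. We turn this into a product decomposition by engulfing and a stabilization argument in the style of Mazur.

A {\em $j$-handlebody} is a compact manifold built from handles of index at most $j$. We use two classical theorems.
\begin{itemize}
\item (Wall \cite{Wl}) If $N$ is a compact smooth $m$-manifold and $(N,\partial N)$ is $r$-connected with $r\leq m-4$, then $N$ is an $(m-r-1)$-handlebody.
\item (Stallings \cite{St}) Let $U$ be open in a PL $m$-manifold $M$, with $(M,U)$ $r$-connected and $r\leq m-3$. Then each compact polyhedron of dimension at most $r$ in $M$ lies in $h(U)$ for some PL homeomorphism $h$ of $M$.
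\end{itemize}

\step{1}{$M$ is exhausted by $k$-handlebodies}
Let $\Gamma\supset\mathcal I_g$ be the level $3$ subgroup, which is torsion-free. The boundary of $\Tbar$ is homotopy equivalent to the curve complex, which is simply connected (\cite{Ha}; see also \cite{I3}). So $\Tbar/\Gamma$ is $2$-connected relative to its boundary, and by Wall's theorem it is an $(m-3)$-handlebody. Lift the handles to $\Tbar/\mathcal I_g$. Each compact subset of $M$ lies in a finite subhandlebody, and hence in a regular neighborhood of a compact polyhedron of dimension at most $m-3$.

Write $K$ as an increasing union of finite complexes $K_i$, adding one cell at a time. We construct regular neighborhoods $N_i\subset M$ of polyhedra of dimension at most $k$, with $N_i\subset\Int N_{i+1}$, and homotopy equivalences $K_i\simeq N_i$ compatible with each other and with $K\simeq M$. Given $N_i$, the next cell defines a map $(D^r,S^{r-1})\to(M,N_i)$ with $r\leq k$. As $2k<m$, general position deforms this to an embedded disk meeting $N_i$ exactly in its boundary. Let $N_{i+1}$ be a regular neighborhood of the union. The set $U=\bigcup N_i$ is open, and its inclusion in $M$ is a homotopy equivalence.

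By Stallings' theorem and uniqueness of regular neighborhoods, each compact subset of $M$ lies in the interior of some $N=h(N_i)$. By the Cairns--Hirsch theorem \cite{HM} we may move $\partial N$ slightly to make it smooth. Since $N$ has a spine of dimension at most $k$, the pair $(N,\partial N)$ is $(m-k-1)$-connected. By Wall's theorem $N$ is a $k$-handlebody. Thus $M=\bigcup M_i$, where the $M_i$ are smooth $k$-handlebodies and $M_i\subset\Int M_{i+1}$.

\step{2}{Each $M_i$ is a product}
We claim that a $k$-handlebody of dimension $2k+4$ is, after rounding corners, the product of $D^3$ with a $k$-handlebody of dimension $2k+1$. By induction, consider a handle of index $1\leq r\leq k$ attached to such a product $Y\times D^3$. By general position its attaching sphere misses $(\text{spine of }Y)\times S^2$. So the sphere can be isotoped into $\partial Y\times D^3$, and then into $\partial Y\times0$. Its normal bundle in $\partial Y$ is stably trivial of rank $2k+1-r>r-1$, so it is trivial. Since
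$$\pi_{r-1}{\rm O}(2k+1-r)\to\pi_{r-1}{\rm O}(2k+4-r)$$
is onto, the given framing is the stabilization of a framing in $\partial Y$. The handle is therefore the product of $D^3$ with a handle attached to $Y$. This proves the claim, and we write $M_i=W_i\times D^3$.

\step{3}{The inclusions are products}
Let $j_i:W_i\times D^3\to\Int(W_{i+1}\times D^3)$ be the inclusion. The Stiefel manifold of $3$-frames in $\R^m$ is $(m-4)$-connected, and $k\leq m-4$. So $dj_i$ is homotopic, through fiberwise isomorphisms, to $\beta\oplus{\rm Id}$ for some bundle map $\beta:TW_i\to TW_{i+1}$.

By immersion theory \cite{Ph}, regular homotopy classes of codimension zero immersions of a handlebody with no top-dimensional handles correspond bijectively to homotopy classes of fiberwise isomorphisms of tangent bundles. So $j_i$ is regularly homotopic to
$$j_i'(w,v)=(f_i(w),v/2)$$
for some immersion $f_i:W_i\to\Int W_{i+1}$. As $2k<\dim W_{i+1}$, we can make $f_i$ injective on a $k$-dimensional spine of $W_i$, and hence near it. After shrinking $W_i$ toward the spine, $f_i$ is an embedding. As $2k+2\leq m$, we can likewise make the regular homotopy injective on the spine at all times. Shrinking again shows that $j_i$ and $j_i'$ are isotopic.

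By isotopy extension, the direct limit of the $M_i$ depends only on the isotopy classes of the bonding maps. Hence $M$ is diffeomorphic to $W\times\R^3$, where $W$ is the direct limit of the $W_i$ under the $f_i$.

\step{4}{The metric}
Let ${\rm O}(3)$ act on the factor $\R^3$. Choose an invariant Riemannian metric $g_0$ on $M$ and an invariant proper smooth function $f:M\to[0,\infty)$. For a positive smooth function $\epsilon\leq1$ on $[0,\infty)$, put
$$g_1=\epsilon(f)^2g_0+df^2.$$
This metric is invariant. It is complete because $f$ is proper and $1$-Lipschitz. Its volume element is at most $\epsilon(f)^{m-1}(1+|df|_{g_0}^2)^{1/2}$ times that of $g_0$, so its volume is finite if $\epsilon$ decays fast enough. The metric and the action both lift to $\T\cong\widetilde W\times\R^3$.
\done

\section{Proof of Theorem \ref{theorem:sharp}(b)}

Put $\Lambda=\Mod^\pm(S)$. The fixed sets of its nontrivial elements have codimension at least $2$. So $\T/\Lambda$ contains a properly embedded smooth ray missing the singular set. A thin closed tubular neighborhood of this ray lifts to a set $H\subset\T$ whose $\Lambda$-translates are disjoint and locally finite. Proper rays in $\R^m$ are unknotted for $m\geq4$, so both $H$ and $\T-\Int H$ are closed half-spaces. Let $\Omega=\T-\Lambda\cdot\Int H$.

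Attaching half-spaces along boundary components only adds open collars. So it does not change the interior of a manifold, up to a diffeomorphism that is the identity outside arbitrarily thin collars. In particular $\Int\Omega$ is $\Lambda$-equivariantly diffeomorphic to $\T$, and $\Int\Omega\cup\partial H$ is a closed half-space.

Let $\Lambda'=\Lambda*\langle\tau\rangle$ with $\tau^2=1$, and identify $\partial H$ with $\R^{m-1}$. Form a manifold $X$ from $\Lambda'\times_\Lambda\Omega$ by gluing $(h,y)$ to $(h\tau,-y)$ for $y\in\partial H$, using invariant collars to define the smooth structure. Then $X$ is a tree of copies of $\Omega$, on which $\Lambda'$ acts smoothly, faithfully and properly. The involution $\tau$ exchanges the two sides of $\partial H$ and fixes only the origin of $\partial H$.

We claim that $X$ is $\Lambda$-equivariantly diffeomorphic to $\T$. Let $X_j$ be the interior of the union of the copies of $\Omega$ at distance at most $j$ from the base copy. Then $X_0\cong\T$, and $X_{j+1}-X_j$ is a disjoint union of closed half-spaces that $\Lambda$ permutes freely. So there is an equivariant diffeomorphism $h_j:X_j\to X_{j+1}$ that is the identity on any prescribed compact set. Choose compact sets $C_j$ exhausting $X_0$, and compact sets $C_j'\subset X_j$ exhausting $X$. Take $h_j$ to be the identity on $C'_j\cup h_{j-1}\cdots h_0(C_j)$. The compositions $h_j\cdots h_0$ are eventually constant on each compact set. Their limit is an equivariant open embedding $X_0\to X$ whose image contains every $C_j'$. This proves the claim.

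Finally, a smooth proper action preserves some complete Riemannian metric. For such a metric on $X\cong\T$, the isometry $\tau$ has derivative $-{\rm Id}$ at its isolated fixed point, so it is the geodesic symmetry there.
\done

\end{document}
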